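\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mD}{\mathsf{D}}
\newcommand{\mH}{\mathsf{H}}
\newcommand{\mK}{\mathsf{K}}
\newcommand{\mP}{\mathsf{P}}
\newcommand{\mQ}{\mathsf{Q}}
\newcommand{\mS}{\mathsf{S}}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Regularity of phase-field limits]{Almost everywhere regularity of
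phase-field limits in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in three dimensions every sharp interface limit of
stationary points of the Cahn--Hilliard energy is a smooth surface almost
everywhere. Nothing is assumed about stability, Morse index or
multiplicity. If the limit chemical potential is not zero, then outside
a closed null set the interface splits into a constant mean curvature
surface of multiplicity one and a minimal hidden boundary, and neither
part accumulates at the other.

This follows from a regularity theorem for integral varifolds that obey
the Gibbs--Thomson law. The same theorem shows that every stationary
integral $2$-varifold in a smooth Riemannian $3$-manifold is regular
almost everywhere. We give applications to the Cahn--Hilliard,
Ohta--Kawasaki and Allen--Cahn equations.
\end{abstract}
\maketitle

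%==============================================
\section{Introduction}\label{sec:intro}
%==============================================
Diffuse interface models describe the boundary between two phases by a
thin layer. When the thickness of the layer tends to zero, one expects
equilibria to approach classical surfaces of constant mean curvature.
Compactness arguments give much less, namely a varifold. For minimizers
and stable equilibria, regularity theory turns this varifold into a
surface. For general equilibria several layers can collapse onto each
other, and it is a basic question whether the limit is a surface at all.

We answer this question in the physical dimension three. The limit is
smooth outside a closed set of area zero.

\subsection{The Gibbs--Thomson law and hidden boundaries}
Let $W(s)=\frac14(1-s^2)^2$ and $\sigma=\int_{-1}^1\sqrt{W/2}\,ds$. To
a function $u_\eps$ on $\Omega\subset\R^n$ one associates the energy
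measure and the chemical potential
\begin{equation}\label{eq:pf}
 \mu_\eps=\Big(\frac\eps2|\nabla u_\eps|^2+\frac1\eps W(u_\eps)\Big)dx,
 \qquad f_\eps=-\eps\Delta u_\eps+\frac1\eps W'(u_\eps).
\end{equation}
Suppose that the energies are bounded and that $f_\eps\to f$ weakly in
$W^{1,p}$, $p>n$. Along a subsequence $u_\eps\to u\in
BV(\Omega,\{-1,1\})$ and $\mu_\eps\to2\sigma\mu$, where $\mu$ is the
weight of an integral varifold \cite{HT,Ton}. The measure $\mu$ lives on
the \emph{phase boundary} $\partial^*\{u=1\}$ and on a \emph{hidden
boundary}, which has the same phase on both sides. R\"oger and Tonegawa
\cite{RT} proved that the Gibbs--Thomson law $\sigma H=f$ holds almost
everywhere on the phase boundary. They also showed that where $f\ne0$
the phase boundary has multiplicity one and hidden boundaries occur in
only one of the phases.

The regularity of hidden boundaries is left open in \cite[Section
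7.1]{RT} for $n\ge3$. There are two difficulties. Away from the phase
boundary one has only a stationary integral varifold. In addition, the
two parts could be mixed. Surfaces of fixed constant mean curvature,
made of two sheets joined by many small necks, can converge to a double
plane \cite{GB}. Patches of such surfaces might accumulate at a Cantor
set of positive area that carries a hidden boundary. The possibility of
such complicated merging is emphasized in \cite[Section 1.2]{BW}.

\subsection{Main results}
We state the theorem first for phase fields. The general version for
varifolds is Theorem \ref{the:main}.

\begin{theorem}\label{the:intro}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and $p>3$. Let
$u_\eps\in W^{3,p}(\Omega)$ satisfy $\sup_\eps\mu_\eps(\Omega)<\infty$
and
\[
 u_\eps\to u\ \text{ in }L^1(\Omega),\qquad \mu_\eps\to2\sigma\mu,\qquad
 f_\eps\to f\ \text{ weakly in }W^{1,p}(\Omega),
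\]
where $f$ is locally Lipschitz. Put
$\Omega_f=\{f\ne0\}\cup\operatorname{int}\{f=0\}$. Then there is a
relatively closed set $S\subset\Omega_f$ with $\Ha^2(S)=0$ such that
every $x\in(\spt\mu\cap\Omega_f)\setminus S$ has a neighborhood in which
one of the following holds.
\begin{enumerate}
\item $\spt\mu$ is an embedded $C^2$ surface of multiplicity one. It
separates the two phases and satisfies $\sigma H=f$ classically.
\item $\spt\mu$ is a smooth embedded minimal surface of constant
multiplicity $N\ge2$. If $f(x)\neq0$, then $N$ is even and
$u=-\operatorname{sign}f(x)$ almost everywhere in the neighborhood.
\end{enumerate}
\end{theorem}

For stationary points of the Cahn--Hilliard equation $f$ is constant, so
$\Omega_f=\Omega$. Our proof works in any smooth ambient metric, and the
case $f=0$ gives the following.

\begin{theorem}\label{the:stat}
The singular set of a stationary integral $2$-varifold in a smooth
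Riemannian $3$-manifold has $\Ha^2$-measure zero.
\end{theorem}

\begin{remark}
The varifold statement is false on the boundary of $\{f=0\}$, even for
smooth $f$; see Remark \ref{rem:sharp}. We do not obtain a bound for the
dimension of $S$, and we do not settle the case $n\ge4$. The main use of
the dimension is in Section \ref{subsec:grow}, where necks are enclosed
in small discs.
\end{remark}

\subsection{Related results and main techniques}
Allard's theorem \cite{All} gives regularity near points of density one,
and shows that a stationary integral varifold is regular on an open
dense subset of its support. One-dimensional stationary varifolds are
described in \cite{AA}. A bound on the mean curvature does not imply
almost everywhere regularity, by an example of Brakke \cite[6.1]{Bra}.
Strong results for phase fields are known when the Morse index is
bounded; see \cite{TW,CM,LLW} for $f=0$ and \cite{BW} for $f>0$. They
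all rest on the second variation.

Without stability, Brena, De Lellis and Franceschini \cite{BDF} proved
that stationary integral varifolds are $C^\infty$-rectifiable, and
Hirsch and Spolaor \cite{HS} treated two-dimensional stationary
multivalued maps. The closest result is the recent preprint \cite{OAI}.
It proves almost everywhere regularity of stationary integral varifolds
of every dimension and codimension in Euclidean space and in round
spheres. In particular Theorem \ref{the:stat} for $\R^3$ and
$\mathbb S^3$, and Theorem \ref{the:intro} for $f=0$, are due to
\cite{OAI}. For $f\neq0$ that theorem applies only outside the
\emph{closure} of the phase boundary, which could a priori contain the
whole hidden boundary. We do not use \cite{OAI}, and we make no claim
about how our method compares with the one used there.

At a typical point of multiplicity $Q\ge2$ we measure the distance of
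$\mu$ from the best minimal surface. We show that this distance vanishes
to infinite order, and then that it vanishes identically. The scheme
goes back to Almgren \cite{Alm}, and minimal comparison surfaces are
used as in \cite{BDF}. The sign condition of \cite{RT} makes the
linearized problem a relative of $-\Delta v=\operatorname{sign}v$. For
that equation unique continuation was proved by Soave and Weth \cite{SW}
and by Soave and Terracini \cite{ST}. Like the latter authors we use a
monotonicity formula of Weiss type \cite{Wei}.

The obstacle is that the excess of area need not equal half the
Dirichlet energy to leading order, because necks contribute a defect. We
control it in two steps. The first is an almost monotonicity formula for
\emph{pairs} of tangent planes, Lemma \ref{lem:inter}. It comes from
Tartar's quadratic inequality for divergence-free tensors \cite{Tar},
and it shows that all steep parts of the varifold lie over discs of
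small total \emph{radius}. (Serre's inequality for such tensors
\cite{Ser} is used for stable phase fields in \cite{LLW}.) In the second
step we grow these discs by the ball construction of Jerrard and Sandier
\cite{Jer,San}. The first variation then shows that the tilt in them is
nearly isotropic and much larger than the defect. The defect is
therefore absorbed by the square term that one usually discards in a
monotonicity formula.

\subsection{Organization of the paper}
Section \ref{sec:nota} defines the class of varifolds and Section
\ref{sec:claim} states the regularity theorem. In Section \ref{sec:loc}
we localize at a typical point and formulate the defect estimate,
Proposition \ref{prop:defect}. Section \ref{sec:proof} deduces the
theorem from this estimate, and Section \ref{sec:defect} proves the
estimate. Section \ref{sec:appl} contains the applications.

%==============================================
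\section{Notations and assumptions}\label{sec:nota}
%==============================================
Let $(M,g)$ be a smooth Riemannian $3$-manifold without boundary, not
necessarily complete. For an integral $2$-varifold $V$ we write $\mu$
for its weight, $N$ for its density, $\nu$ for a unit normal, and
$\nabla^V$, $\dv_V$ for tangential derivatives. Balls in $M$ are denoted
by $B^3_\rho(x)$ and discs in $\R^2$ by $B_\rho(y)$, with
$B_\rho=B_\rho(0)$.

\begin{definition}\label{def:pair}
Let $f$ be locally Lipschitz on $M$. An integral $2$-varifold $V$ and a
set $E$ of locally finite perimeter form a \emph{Gibbs--Thomson pair}
with potential $f$ if the following hold.
\begin{enumerate}
\item $\partial^*E=\{N\text{ odd}\}$ up to an $\Ha^2$-null set.
\item For every compactly supported $C^1$ vector field $X$,
\begin{equation}\label{eq:fv}
 \int\dv_VX\,d\mu=\int_E\dv_g(fX).
\end{equation}
\item At $\mu$-almost every point with $N\ge2$, the set $E$ has density
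$0$ if $f>0$ and density $1$ if $f<0$.
\end{enumerate}
\end{definition}

A point of $\spt\mu$ is \emph{regular} if near it $V$ is a constant
multiple of an embedded $C^2$ surface. Otherwise it is \emph{singular}.

The varifolds that we consider have locally bounded mean curvature, also
after a local isometric embedding of $M$ into a Euclidean space. So
Allard's compactness and regularity theorems and the Michael--Simon
Sobolev inequality are available \cite{Sim}. Locally uniformly in
$x\in\spt\mu$ we have
\begin{equation}\label{eq:ahl}
 C^{-1}\rho^2\le\mu(B^3_\rho(x))\le C\rho^2 .
\end{equation}

We call $x_0$ \emph{generic} if $V$ has a tangent plane of multiplicity
$Q=N(x_0)\in\mathbb N$ at $x_0$ and if, in normal coordinates
$x=(x',x_3)$ in which this plane is $\{x_3=0\}$,
\begin{equation}\label{eq:generic}
 \mu\big(B^3_r(x_0)\setminus\{N=Q\}\big)=o(r^2),\qquad
 \int_{B^3_r(x_0)}x_3^2\,d\mu=O(r^6).
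\end{equation}
Almost every point is generic. Indeed $V$ is $C^2$-rectifiable by
\cite{Men}, and a $C^2$-rectifiable integral varifold with mean
curvature in $L^2_{\mathrm{loc}}$ has quadratic decay of the height
excess almost everywhere \cite[Theorem 3.1]{Sch}. Both results hold in
any codimension.

%==============================================
\section{Statement of results}\label{sec:claim}
%==============================================
The link with phase fields is the following known theorem.

\begin{theorem}[{\cite{Ton}, \cite[Theorems 3.1 and 3.2]{RT}}]
\label{the:RT}
Under the assumptions of Theorem \ref{the:intro}, $\mu$ is the weight of
an integral varifold $V$, and $(V,\{u=1\})$ is a Gibbs--Thomson pair
with potential $f/\sigma$.
\end{theorem}

Theorems \ref{the:intro} and \ref{the:stat} are thus consequences of the
next statement.

\begin{theorem}\label{the:main}
Let $V$ be an integral $2$-varifold in $M$.
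\begin{enumerate}
\item If $V$ is stationary, then $\mu$-almost every point is regular.
\item If $(V,E)$ is a Gibbs--Thomson pair with potential $f$, then
$\mu$-almost every point of $\{f\neq0\}$ is regular. Moreover,
$\mu$-almost every point of $\{f\neq0,\ N\ge2\}$ has a neighborhood that
does not meet $\partial^*E$ and in which $V$ is an even multiple of a
smooth minimal surface.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:sharp}
Let $d\ge0$ be a smooth function on $\R$ whose zero set is a Cantor set
of positive measure. The two graphs $x_3=\pm d(x_1)$ and the region
between them form a Gibbs--Thomson pair with the smooth potential
$f=-d''(1+d'^2)^{-3/2}$. Its singular set has positive area and lies in
the boundary of $\{f=0\}$.
\end{remark}

%==============================================
\section{Localization}\label{sec:loc}
%==============================================
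Points of density one are regular by Allard's theorem and Schauder
estimates. Replacing $(E,f)$ by $(M\setminus E,-f)$ preserves Definition
\ref{def:pair}. So it suffices to treat the following situation.

\begin{assumption}\label{ass:x0}
The point $x_0$ is generic and $Q=N(x_0)\ge2$. Either $V$ is stationary,
in which case we put $f=0$ and $E=\emptyset$, or else $f(x_0)>0$, $Q$ is
even, and $E$ has density $0$ at $x_0$.
\end{assumption}

\subsection{The excess}
We use the coordinates of \eqref{eq:generic}. Fix a small $r_*$ and put
$C_r=B_r\times(-r_*,r_*)$. By \eqref{eq:ahl}, $\spt\mu\cap C_{r_*}$ lies
in the cone $\{|x_3|\le|x'|\}$. So does $E\cap C_{r_*}$, up to a null
set. Let $\varpi$ be the measure $f\chi_E\,d\mathrm{vol}$. Slicing $E$
by vertical lines gives, for Borel sets $A\subset B_{r_*}$,
\begin{equation}\label{eq:slice}
 \varpi(\{x'\in A\})\le C\sup f\int_{\partial^*E\cap\{x'\in A\}}|x_3|\,d\mu .
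\end{equation}

Let $\mathcal A(r)$ be the set of functions $w$ on $B_r$ whose graph is
a minimal surface in $M$ and which satisfy $|D^jw|\le r^{3/2-j}$ for
$2\le j\le6$. We define
\begin{equation}\label{eq:F}
 F(r)=\inf_{w\in\mathcal A(r)}\int_{C_r}|x_3-w(x')|^2d\mu+r^2\varpi(C_r).
\end{equation}
The function $F$ is nondecreasing. The small minimal graph over $B_{2r}$
with zero boundary values satisfies $|D^jw|\le Cr^{2-j}$. Hence
\eqref{eq:generic} and \eqref{eq:slice} give $F(r)=O(r^6)$.

Every $w\in\mathcal A(r)$ is within $Cr^{3/2}$ of an affine function. If
the integral in \eqref{eq:F} is $O(r^5)$, then \eqref{eq:generic} bounds
this affine function, and $|w|+r|\nabla w|\le Cr^{3/2}$.

Suppose that $F(r)=0$ for some small $r$. Then $E\cap C_r$ is null, and
by compactness $\spt\mu\cap C_r$ lies in a minimal graph. The constancy
theorem gives the conclusion of Theorem \ref{the:main} at $x_0$. We will
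therefore derive a contradiction from the following.

\begin{assumption}\label{ass:false}
$F(r)>0$ for all $r>0$.
\end{assumption}

\subsection{The first variation at one scale}
Consider numbers $r,\delta,\theta$ with
\begin{equation}\label{eq:scale}
 F(r)<\delta^2r^4,\qquad 0<\delta\le r^{3/4},\qquad
 |\log\delta|^{-3}\le\theta\le10^{-2}.
\end{equation}
We dilate by $1/r$ and keep the names of all objects. Then $0\le f\le
Cr$, $|\nabla f|\le Crf$ and $\varpi(C_1)\le\delta^2$. Put
$\kappa=r^{1/2}$.

All statements below hold for small $r$, uniformly in $\delta$ and
$\theta$. Constants may depend on $M$, $V$, $f$ and $x_0$. We write
$a\lesssim b$ for $a\le C\theta^{-C}b$. Note that $C\theta^{-C}$ is
smaller than any fixed negative power of $\delta$. Finitely many of the
steps below require a slightly smaller disc than the step before. We
decrease the radius by $\theta/100$ each time, so that all conclusions
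hold over $B:=B_{1-\theta}$, with room to spare.

A \emph{reference surface} is a minimal graph $\Sigma$ over one of these
discs, given by a function $w$ with $\|w\|_{C^6}\le C\kappa$ and
$\int|x_3-w|^2d\mu\lesssim\delta^2$. Almost minimizers in \eqref{eq:F}
are examples. We use Fermi coordinates $(y,t)$: the point $(y,t)$ lies
at signed distance $t$ on the normal geodesic through $(y,w(y))$. Then
$|t|$ is comparable to $|x_3-w(x')|$, and $|y-x'|\le C|t|$. By
\eqref{eq:ahl} we have $|t|\lesssim\delta^{1/2}$ on $\spt\mu$, and hence
on $E$. In particular test fields need no cutoff in $t$.

The metric is $dt^2+g_t$ and is $C\kappa$-close in $C^3$ to the
Euclidean one. On the base, $\nabla$, $\dv$, $\Delta$, inner products
and the area measure $\mA$ refer to $g_0$. Put $\pi(y,t)=y$ and
$J=(\det g_t/\det g_0)^{1/2}$. Since $\Sigma$ is minimal,
\[
 \partial_t\log J=-\mathsf q\,t+O(t^2),\qquad
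 |\log J|+|\nabla\log J|\le C\kappa t^2,\qquad|\mathsf q|\le C\kappa,
\]
where $\mathcal L=\Delta+\mathsf q$ is the Jacobi operator. Write
$\nu=c\,\partial_t-\xi$ with $c\ge0$ and $\xi\perp\partial_t$. Then
$|\xi|^2=1-c^2$ and $\nabla^Vt=|\xi|^2\partial_t+c\,\xi$. We define
measures on $B$ by
\begin{gather*}
 \mD=\pi_\#(|\xi|^2\mu),\qquad\mH=\pi_\#(t^2\mu),\qquad\mP=\pi_\#\varpi,\\
 \mS=2\big(\pi_\#(J^{-1}\mu)-Q\mA\big)-\mD .
\end{gather*}
The signed measure $\mS$ is the \emph{defect}.

\begin{lemma}\label{lem:id}
Over $B$ we have $\mD(B)+\|t\|^2_{L^{22}(\mu)}\lesssim\delta^2$, and
$|t|\le\delta^{9/10}$ on $\spt\mu$ and on $E$. For compactly supported
functions $\zeta,\psi$ and vector fields $Y$ on $B$,
\begin{align}
 \int\zeta^2d\mD&\le C\int(\zeta^2+|\nabla\zeta|^2)\,d\mH+C\int\zeta^2d\mP,
 \label{eq:cacc}\\
 \int\psi\,d(\mD-\mP)+\int t\,\xi\cdot\nabla\psi\,d\mu
 &\doteq O(\kappa)\int|\psi|\,d\mH,\label{eq:outer}\\
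 \int\dv Y\,d\mH+2\int t\,\xi\cdot Y\,d\mu&\doteq0,\label{eq:chain}
\end{align}
and
\begin{multline}\label{eq:inner}
 \int\dv Y\,d(\mD+\mS-2\mP)-2\int\xi\cdot\nabla_\xi Y\,d\mu\\
 \doteq O(\kappa)\Big(\int(|Y|+|\nabla Y|)\,d\mH+\int|Y|\,d\mP\Big).
\end{multline}
Here $\doteq$ denotes equality up to $\delta^{5/2}$ times the $C^1$ norm
of $\psi$ or $Y$. Moreover
\begin{equation}\label{eq:mean}
 \Big|\int(t\dv Y+\xi\cdot Y)\,d\mu\Big|\lesssim\delta^2\|Y\|_{C^1},\qquad
 \Big|\int t\,\mathcal L\psi\,d\mu\Big|\lesssim\delta^2\|\psi\|_{C^2}.
\end{equation}
\end{lemma}

\begin{proof}
Extend $Y$ independently of $t$. With $L_Y$ the Lie derivative,
\begin{align*}
 \dv_VY&=\dv Y+Y\log J-\tfrac12(L_Yg_t)(\xi,\xi),\\
 \dv_V\partial_t&=\partial_t\log J-\tfrac12(\partial_tg_t)(\xi,\xi).
\end{align*}
Insert $X=\zeta^2t\,\partial_t$ in \eqref{eq:fv}. Since $|t|$ is small,
Young's inequality gives \eqref{eq:cacc}, and so
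$\mD(B)\lesssim\delta^2$. As $|\nabla^Vt|=|\xi|$ and $V$ is
two-dimensional, the Sobolev inequality gives the bound in $L^{22}$. With
\eqref{eq:ahl} it implies $\sup|t|^{24}\lesssim\delta^{22}$.

Next insert $X=\psi t\,\partial_t$, $X=t^2Y$ and $X=Y$, and use $\int\dv
Y\,d\mA=0$. This gives \eqref{eq:outer}--\eqref{eq:inner}. Each term
omitted there is bounded by $C\sup|t|\,(\mD+\mH+\mP)(B)$ times the $C^1$
norm. Finally $X=tY$ gives the first estimate in \eqref{eq:mean}, and
$X=\psi\,\partial_t$ gives $|\int(\xi\cdot\nabla\psi-\mathsf
qt\psi)\,d\mu|\lesssim\delta^2\|\psi\|_{C^1}$. The choice $Y=\nabla\psi$
yields the second estimate.
\end{proof}

For $\mS=0$ these are the variational identities of a multivalued
function. The next proposition shows that $\mS$ does no harm. Its proof
is given in Section \ref{sec:defect}.

\begin{proposition}\label{prop:defect}
There is an absolute constant $\gamma\in(0,1/200)$ such that the
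following holds for every reference surface.
\begin{enumerate}
\item $|\pi_\#\mu-Q\mA|(B)\le\delta$. There is a Borel set $G\subset B$
with $\mA(B\setminus G)\le\delta$ such that $|\xi|\le\delta^\gamma$
holds $\mu$-almost everywhere over $G$, and
$\sum_{x\in\pi^{-1}(y)}N(x)=Q$ for almost every $y\in G$.
\item Let $\psi$ be Lipschitz with compact support in $B$. On $\spt\psi$
let $e(y)$ be a unit vector field with Lipschitz constant at most
$K\ge1$, and let $b(y)$ be a Borel function with $|b|\le K$. Then
\begin{equation}\label{eq:defect}
 \Big|\int\psi\,d\mS\Big|\le\frac12\int|\psi|\,(\xi\cdot e+bt)^2d\mu
 +K^2\delta^{2+\gamma}\|\psi\|_{\Lip}.
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{Centered surfaces}
We note two consequences of part (1). First, let $h$ be $1$-Lipschitz on
a disc of radius at least $\delta^\gamma/2$, with $\int
h^2d\mu\lesssim\delta^2$. Then
\begin{equation}\label{eq:close}
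 \sup|h|\lesssim\delta^{1/2},\qquad\int h^2d\mA\lesssim\delta^2.
\end{equation}
Indeed $|h|\ge\frac12\sup|h|$ on a set of area at least
$C^{-1}\min(\sup|h|,\delta^\gamma)^2$, and $\pi_\#\mu$ differs from
$Q\mA$ by at most $\delta$.

Second, let $\Sigma'=\{t=h(y)\}$ with $\|h\|_{C^4}\lesssim\delta$, and
let $(y',t')$ be its Fermi coordinates. Then $|y'-y|\lesssim\delta$ and
$|t'-(t-h)|\lesssim\delta|t-h|$. Hence
\begin{equation}\label{eq:change}
 \Big|\int\psi(y')\,t'\,d\mu-\int\psi(y)\,t\,d\mu+Q\int\psi h\,d\mA\Big|
 \lesssim\delta^2\|\psi\|_{C^1}.
\end{equation}

\begin{lemma}\label{lem:center}
There is a reference surface that belongs to $\mathcal A((1-\theta)r)$
in the original scale and is \emph{centered}, that is,
\begin{equation}\label{eq:center}
 \Big|\int\psi\,t\,d\mu\Big|\lesssim\delta^2\|\psi\|_{C^1}
 \qquad\text{for }\psi\in C^1_c(B).
\end{equation}
For this surface and $\delta^\gamma\le\rho\le1-\theta$,
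\begin{align}
 (\mH+\rho^2\mP)(B_{(1-\theta)\rho})&\le Cr^{-4}F(\rho r)+\delta^{2+\gamma},
 \label{eq:comp1}\\
 r^{-4}F((1-\theta)\rho r)&\le C(\mH+\rho^2\mP)(B_\rho).\label{eq:comp2}
\end{align}
\end{lemma}

\begin{proof}
Start from an almost minimizer in \eqref{eq:F}. Take concentric discs
$B\Subset B'\Subset B''$ and a cutoff $\chi\in C_c^\infty(B'')$ that
equals $1$ within distance $\theta/100$ of $B'$. Since $\mathsf q$ is
small, $\mathcal L$ has a Dirichlet inverse $\mathcal G$ on $B''$. For
$\psi\in C^1_c(B')$ we have $\psi=\mathcal L(\chi\mathcal
G\psi)-[\mathcal L,\chi]\mathcal G\psi$. Define $v$ on $B'$ by
\[
 Q\int\psi v\,d\mA=-\int t\,[\mathcal L,\chi]\mathcal G\psi\,d\mu .
\]
Then $\mathcal Lv=0$. The estimates for the Green function off the
diagonal give $\|v\|_{C^m}\lesssim\delta$ for each fixed $m$. By
\eqref{eq:mean} and Schauder estimates, $\int\psi t\,d\mu$ and
$Q\int\psi v\,d\mA$ differ by $\lesssim\delta^2\|\psi\|_{C^1}$.

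The contraction principle gives a minimal surface $\{t=h(y)\}$ over $B'$
with $h=v$ on $\partial B'$ and $\|h-v\|_{C^m}\lesssim\delta^2$. It is
centered by \eqref{eq:change}. We have changed $w$ by $\lesssim\delta$
in $C^6$. Passing from $\mathcal A(r)$ to $\mathcal A((1-\theta)r)$
relaxes the rescaled bounds by at least $\theta r^{1/2}/2$, which is
larger. This proves the first assertion. From now on the coordinates
refer to the new surface.

Since $|y-x'|\le C\delta^{9/10}\ll\theta\rho$ on $\spt\mu$ and on $E$,
the definition of $F$ gives \eqref{eq:comp2}, and also the bound for
$\mP$ in \eqref{eq:comp1}. For the bound on $\mH$ take an almost
minimizer for $F(\rho r)$ and write it as $\{t=h(y)\}$ over
$B_{(1-\theta/2)\rho}$. Then \eqref{eq:close} applies to $h$, and
$|D^2h|\le C\rho^{-1/2}$. Let $\zeta$ be a cutoff for this disc with
$\zeta=1$ on $B_{(1-\theta)\rho}$. Interpolation gives $\|\zeta
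h\|_{C^1}\le\delta^{1/5}$. Now \eqref{eq:comp1} follows from
\eqref{eq:center} and
\[
 \int\zeta t^2d\mu\le\int\zeta(t-h)^2d\mu+2\int\zeta h\,t\,d\mu .\qedhere
\]
\end{proof}

%==============================================
\section{Proof of Theorem \ref{the:main}}\label{sec:proof}
%==============================================
\subsection{A weighted identity}
On $B\setminus\{0\}$ put
\[
 \tau=-\log|y|,\qquad\mathsf n=|\nabla\tau|,\qquad
 e=\nabla\tau/\mathsf n,\qquad Z=\nabla\tau/\mathsf n^2 .
\]
Then $\mathsf n|y|=1+O(\kappa)$, $\nabla Z=-\mathrm{Id}+O(\kappa)$ and
$\Delta\tau=O(\kappa)\mathsf n^2$. For a smooth function $b=b(\tau)$
define
\[
 \mK=\mathsf n^2\mH,\qquad
 \mQ_b=\pi_\#\big((\xi\cdot e+b\,\mathsf n\,t)^2\mu\big).
\]

\begin{lemma}\label{lem:weight}
Let $\Phi(\tau)$ be smooth with compact support in $B\setminus\{0\}$,
and $\omega=\Phi'$. Then
\begin{multline}\label{eq:weight}
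 \int2\omega\,d\mQ_b+\int\big(2(b\omega)'-\tfrac12\omega''-2b^2\omega\big)d\mK
 +\int(\omega-4\Phi)\,d\mP-\int(\omega+\Phi\dv Z)\,d\mS\\
 \doteq O(\kappa)\Big(\int|\Phi|\,d(\mD+\mP)
 +\int\big(|\Phi|+(1+|b|)|\omega|+|\omega'|\big)\,d\mK\Big).
\end{multline}
The norms implicit in $\doteq$ are those of $\Phi Z$, $\omega$ and
$(\omega'-4b\omega)\nabla\tau$.
\end{lemma}

\begin{proof}
We omit error terms of the stated form. Identity \eqref{eq:inner} with
$Y=\Phi Z$ reads
\[
 \int\omega\big(2(\xi\cdot e)^2-|\xi|^2\big)d\mu+2\int(\omega-2\Phi)\,d\mP
 -\int(\omega+\Phi\dv Z)\,d\mS=0 .
\]
Add \eqref{eq:outer} with $\psi=\omega$. The coefficient of $\mP$
becomes $\omega-4\Phi$. The integrand of $\mu$ becomes
\[
 2\omega(\xi\cdot e)^2+\omega'\mathsf nt\,\xi\cdot e
 =2\omega(\xi\cdot e+b\mathsf nt)^2+(\omega'-4b\omega)\,\mathsf nt\,\xi\cdot e
 -2b^2\omega\,\mathsf n^2t^2 .
\]
Apply \eqref{eq:chain} with $Y=(\omega'-4b\omega)\nabla\tau$ to the
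middle term.
\end{proof}

\subsection{Vanishing to infinite order}
In this subsection $\theta=10^{-2}$.

\begin{lemma}\label{lem:height}
For a centered surface, $\mH(B_{1/2})=o(\delta^2)$ as $r\to0$. Moreover
$F(r)=o(r^6)$.
\end{lemma}

\begin{proof}
Let $\mathsf m=\chi\,\pi_\#(t\mu)$, where $\chi$ is a fixed cutoff equal
to $1$ on $B_{1/2}$. By \eqref{eq:mean} we can write $\partial_a\mathsf
m=j_a+\partial_bm_{ab}$ with measures of mass $\|j_a\|\le C\delta$ and
$\|m_{ab}\|\le C\delta^2$. Let $k_s$ be the heat kernel of $\R^2$ and
$R_a$ the Riesz transforms. For $0<s<s_0:=\delta^{1/2}$,
\[
 k_s*\mathsf m=k_{s_0}*\mathsf m-\int_s^{s_0}\partial_ak_{s'}*j_a\,ds'
 +R_aR_b\big((k_{s_0}-k_s)*m_{ab}\big).
\]
The first term is $O(\delta^{5/4})$ in $L^\infty$ by \eqref{eq:center}.
The second is $O(\delta^{5/4})$ in $L^1$. The third is $O(\delta^2)$ in
weak $L^1$. Letting $s\to0$, we see that the Lebesgue density of
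$\mathsf m$ is at most $\delta^{9/8}$ in modulus, outside a set of area
$o(1)$.

For almost every $y\in G$ whose fiber contains a point with $N=Q$, this
is the only point of $\{N\geq1\}$ in the fiber. If $y\in B_{1/2}$, the
density of $\mathsf m$ at $y$ is then $Qt(1+o(1))$. By
\eqref{eq:generic} and Proposition \ref{prop:defect}(1), we conclude
that $|t|\le\delta^{9/8}$ over $B_{1/2}$ outside a set of $\mu$-measure
$o(1)$. The bound in $L^{22}$ now gives $\mH(B_{1/2})=o(\delta^2)$.

Since $N\neq Q$ almost everywhere on $\partial^*E$, the analogue of
\eqref{eq:slice} in Fermi coordinates gives $\mP(B_{1/2})=o(r\delta)$.
We may take $\delta=Cr$. Then \eqref{eq:comp2} yields $F(r/4)=o(r^6)$.
\end{proof}

\begin{proposition}\label{prop:infinite}
$F(r)=O(r^m)$ for every $m$.
\end{proposition}

\begin{proof}
Put $r_j=e^{-j}$, $a_j=r_j^{-6}F(r_j)$ and $A_j=\sup_{i\ge j}a_i$. Then
$A_j\to0$. Let $\Sigma_j$ be a centered surface for $r=r_j$ and
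$\delta_j^2=2r_j^2a_j$. Fix $0\le\eta\in C_c^\infty((1,3))$ with
$\eta\ge1$ on $[5/4,11/4]$, and put $\eta_j=\eta(\cdot-j)$. In the
original scale define, with the measures belonging to $\Sigma$,
\[
 \mathcal W(\Sigma,j)=\int e^{4\tau}\eta_j\,d(2\mQ_2+\mP-\mS)
 -\frac12\int e^{4\tau}(\eta_j''+4\eta_j')\,d\mK .
\]
All these measures scale like area. So \eqref{eq:defect} gives
$|\mathcal W(\Sigma_j,j)|\le Ca_j$.

\smallskip\noindent\textsc{Step 1.}
Let $\phi\ge0$ have compact support and $\phi'=\eta_j-\eta_{j+1}$. Apply
Lemma \ref{lem:weight} at the scale $r_j$ with $b=2$ and
$\Phi=e^{4\tau}\phi$. The left side of \eqref{eq:weight} equals
\[
 \mathcal W(\Sigma_j,j)-\mathcal W(\Sigma_j,j+1)
 +\int e^{4\tau}\phi\,\big(8\,d\mQ_2-(4+\dv Z)\,d\mS\big).
\]
By \eqref{eq:defect} the last integral is at least
$-C\delta_j^\gamma a_j$. Hence
\begin{equation}\label{eq:W1}
 \mathcal W(\Sigma_j,j)\le\mathcal W(\Sigma_j,j+1)+Cr_j^\gamma a_j .
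\end{equation}

\smallskip\noindent\textsc{Step 2.}
We claim that
\begin{equation}\label{eq:W2}
 |\mathcal W(\Sigma_j,j+1)-\mathcal W(\Sigma_{j+1},j+1)|\le Cr_j^{1/2}a_j .
\end{equation}
Work at the scale $r_j$ with $\delta=\delta_j$, and note that
$\delta_{j+1}\le C\delta$. Write $\Sigma_{j+1}=\{t=h(y)\}$ over
$B_{1/3}$. Both surfaces are minimal, so $h$ solves a linear elliptic
equation with smooth coefficients. By \eqref{eq:close},
$\|h\|_{C^m(B_{1/4})}\le C_m\delta$ for all $m$. Both surfaces are
centered, so \eqref{eq:change} gives $|\int\psi h\,d\mA|\le
C\delta^2\|\psi\|_{C^1}$. By interpolation,
$\|h\|_{C^5(B_{1/5})}\le C\delta^{3/2}$.

The two systems of Fermi coordinates thus differ by $O(\delta^{3/2})$ in
$C^3$. The terms of $\mathcal W$ that involve $\mP$ or are quadratic in
$(t,\xi)$ change by $O(\delta^{5/2})$. The remaining term has the form
$\int\psi(y)\,d\mu-Q\int_{\Sigma_j}\psi(y)$, and it changes by
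\[
 \int\big(\psi(y)-\psi(y')\big)\,d\big(\mu-Q\Ha^2|_{\Sigma_j}\big)
 -Q\Big(\int_{\Sigma_j}\psi(y')-\int_{\Sigma_{j+1}}\psi(y')\Big).
\]
The first integral is $O(\delta^{5/2})$, by Proposition
\ref{prop:defect}(1) and $\int|t|\,d\mu\le C\delta$. The bracket is
$O(\|h\|_{C^1}^2)$ because $\Sigma_{j+1}$ is minimal. This proves
\eqref{eq:W2}.

\smallskip\noindent\textsc{Step 3.}
Sum \eqref{eq:W1} and \eqref{eq:W2} over all smaller scales. Since
$a_i\to0$, we get $\mathcal W(\Sigma_j,j)\le Cr_j^\gamma A_j$. On the
other hand, \eqref{eq:defect} and Lemma \ref{lem:height} give
\[
 \mathcal W(\Sigma_j,j)\ge\int e^{4\tau}\eta_j\,d\mP-o(1)a_j .
\]
Therefore $\varpi(C_{r_{j+3/2}}\setminus C_{r_{j+5/2}})\le
o(1)r_j^4A_j$. Summing again gives $\varpi(C_{r_{j+2}})\le
o(1)r_j^4A_j$. Now use $\Sigma_j$ as a competitor for $F(r_{j+2})$ and
apply Lemma \ref{lem:height}. We obtain $a_{j+2}\le o(1)A_j$, and hence
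$A_{j+2}\le o(1)A_j$.
\end{proof}

\subsection{A three discs inequality}
Put $L(s)=-\log F(e^{-s})$ and $\beta=\gamma/20$. By Assumption
\ref{ass:false}, $L$ is finite. It is nondecreasing, and
$L(s)/s\to\infty$ by Proposition \ref{prop:infinite}.

\begin{proposition}\label{prop:three}
Let $s$ and $\Lambda/s$ be sufficiently large, and let
$\Lambda^{-1}\le\lambda\le s/2$. Put
\[
 \varsigma=10\big(\Lambda^{-1/2}+\lambda e^{-s/8}\big),\qquad
 \lambda'=(1+\beta)(1-\varsigma)\lambda .
\]
If $L(s-\lambda)\ge\Lambda$ and $L(s+\lambda')\ge(1+\beta)^2\Lambda$,
then $L(s)\ge(1+\beta)\Lambda$.
\end{proposition}

\begin{proof}
Take $r=e^{\lambda-s}$, $\delta^2=2e^{-\Lambda}r^{-4}$ and
$\theta=\Lambda^{-2}$. Then $\delta\le e^{-\Lambda/4}$ and
\eqref{eq:scale} holds. We rescale and choose a centered surface. Put
$\lambda''=\lambda+\lambda'$, so that $e^{-\lambda''}\ge\delta^\gamma$,
and let $\mathbf e(\tau)=e^{2\tau}r^{-4}F(re^{-\tau})$. Define $k$, $q$
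and the weights by
\begin{gather*}
 k=r^{1/4}+\Lambda^{-2},\qquad(q+2)\lambda=\beta\Lambda(1+\Lambda^{-1/2}),\\
 \omega_0=e^{q(\tau+k\tau^2/2)},\qquad\Phi_0=\int_0^\tau\omega_0,\qquad
 b=\tfrac12q(1+k\tau).
\end{gather*}
Then $k\lambda\le\varsigma/10$ is small, $q$ is large and $q\theta\le1$.
For $0\le\tau\le3\lambda$ we have $b\le q$,
$0\le\Phi_0\le\omega_0/q$ and
\[
 2(b\omega_0)'-\tfrac12\omega_0''-2b^2\omega_0=\tfrac12kq\,\omega_0 .
\]
Let $\chi(\tau)$ be a cutoff equal to $1$ on
$I=\{10\theta\le\tau\le\lambda''+10\theta\}$ and supported within
$\theta$ of $I$. We apply Lemma \ref{lem:weight} with $\Phi=\chi\Phi_0$
and estimate the integral against $\mS$ by \eqref{eq:defect}. There are
three kinds of terms.

The errors from $\doteq$ and from the last term of \eqref{eq:defect} are
at most $\Lambda^Ce^{Cs}e^{3\beta\Lambda}\delta^{2+\gamma}$. This is less
than $\delta^2$, because $\delta^\gamma\le e^{-5\beta\Lambda}$.

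In the two zones where $\chi$ varies we use \eqref{eq:cacc}, and in the
inner zone also \eqref{eq:comp1}. These zones contribute at most
\[
 \mathcal E:=\Lambda^C\big(\delta^2+\omega_0(\lambda'')\,\mathbf e(\lambda'')\big).
\]

On $I$ we have $|\omega_0+\Phi_0\dv Z|\le\omega_0$, so the square in
\eqref{eq:defect} is absorbed by $2\omega_0\mQ_b$. By \eqref{eq:cacc},
$\int_I\omega_0\,d\mD\le C\int_I\omega_0\,d(q^2\mK+\mP)+\mathcal E$. So
the right side of \eqref{eq:weight} is at most
$C\kappa\int_I\omega_0\,d(q\mK+\mP)+\mathcal E$. Since $\kappa/k\le
r^{1/4}$, this integral is absorbed as well.

We conclude that $\int_I\omega_0\,d(\mK+\mP)\le\mathcal E$, with a
larger exponent $C$. Now bound $\mathbf e(\lambda)$ by \eqref{eq:comp2}.
On $\{\lambda-2\theta\le\tau\le\lambda''+10\theta\}$ use the last
estimate, and on the remaining disc use \eqref{eq:comp1}. This gives
$\omega_0(\lambda)\mathbf e(\lambda)\le\mathcal E$. By the hypotheses,
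\[
 e^{-L(s)}\le\Lambda^C\Big(e^{-\Lambda-(q+2)\lambda}
 +e^{(q+2)\lambda'(1+2k\lambda)-(1+\beta)^2\Lambda}\Big).
\]
We have
$(1-\varsigma)(1+\Lambda^{-1/2})(1+2k\lambda)\le1-\Lambda^{-1/2}$. Hence
both exponents are at most $-(1+\beta)\Lambda-\beta\Lambda^{1/2}$, and
the claim follows for large $\Lambda$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{the:main}}]
Put $\Lambda_j=(1+\beta)^j$ and $s_j=\inf\{s:L(s)\ge\Lambda_j\}$. Then
$s_j\to\infty$, and $s_j/\Lambda_j\to0$ by Proposition
\ref{prop:infinite}. Since $\sum_j\Lambda_j^{-1}<\infty$, there are
arbitrarily large $i$ with $s_i-s_{i-1}>\lambda_i:=\Lambda_{i-1}^{-1}$.
Fix one, and for $j\ge i$ define
\[
 \varsigma_j=10\big(\Lambda_{j-1}^{-1/2}+\lambda_je^{-s_j/8}\big),\qquad
 \lambda_{j+1}=(1+\beta)(1-2\varsigma_j)\lambda_j .
\]
We show by induction that
\[
 \Lambda_{j-1}^{-1}\le\lambda_j\le s_j/3,\qquad\lambda_j<s_j-s_{j-1}.
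\]
Assume this for $j$. Then $\varsigma_j$ is small. Apply Proposition
\ref{prop:three} with $\Lambda=\Lambda_{j-1}$, $\lambda=\lambda_j$ and
$s$ slightly less than $s_j$. Here $L(s-\lambda)\ge\Lambda$ and
$L(s)<\Lambda_j$. So $L(s+\lambda')<\Lambda_{j+1}$, and therefore
$s+\lambda'\le s_{j+1}$. Letting $s\uparrow s_j$ we find
$s_{j+1}-s_j>\lambda_{j+1}$. The other two bounds follow from
$\lambda_j\le\lambda_{j+1}\le s_j/2$.

Now $\sum_j\lambda_je^{-s_j/8}\le\int_0^\infty e^{-s/8}ds$, so
$\sum_j\varsigma_j<\infty$. Hence $s_j\ge\lambda_j\ge c_0\Lambda_j$ for
some $c_0>0$. This contradicts $s_j/\Lambda_j\to0$. Assumption
\ref{ass:false} is therefore false, and the theorem follows.
\end{proof}

%==============================================
\section{Proof of Proposition \ref{prop:defect}}\label{sec:defect}
%==============================================
We work in the rescaled setting \eqref{eq:scale} with a fixed reference
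surface. Of the results above we use only \eqref{eq:slice} and Lemma
\ref{lem:id}.

\subsection{An interaction inequality}
For nearby points $x,\bar x$ let $d=\dist(x,\bar x)$ and
$\Theta=1-g(\nu(x),\nu(\bar x))^2$, where the normals are compared by
parallel transport. Let $p_s(d)=(4\pi s)^{-3/2}e^{-d^2/4s}$. The next
lemma uses only the bound on the mean curvature and the upper bound in
\eqref{eq:ahl}.

\begin{lemma}\label{lem:inter}
Let $\ell$ be small, and let $\varphi\geq0$ be supported in a ball of
radius $10\ell$, with $|D^j\varphi|\le C\ell^{-j}$ for $j\le2$. Then
\[
 I(s)=\iint\varphi(x)\varphi(\bar x)\,p_s(d)\,\Theta\;d\mu(x)\,d\mu(\bar x)
\]
satisfies $I'(s)\ge-C\ell^2/s$ for $0<s\le\ell^4$.
\end{lemma}

\begin{proof}
By \eqref{eq:ahl} the integrals of $p_s$, $|\nabla p_s|$,
$|\partial_sp_s|$ and $d^2|\partial_sp_s|$ against $\mu$ are of order
$s^{-1/2}$, $s^{-1}$, $s^{-3/2}$ and $s^{-1/2}$. Put $a=s^{1/4}\le\ell$.
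Choose functions $\chi_i$ with $\sum\chi_i^2=1$ and $|D^j\chi_i|\le
Ca^{-j}$, supported in balls of radius $a$ with bounded overlap. Put
$\varphi_i=\varphi\chi_i$ and $m_i=\mu(\spt\varphi_i)$. Then $\sum
m_i\le C\ell^2$ and
\[
 1-\sum_i\chi_i(x)\chi_i(\bar x)=\frac12\sum_i|\chi_i(x)-\chi_i(\bar x)|^2
 \le Cd^2a^{-2}.
\]
So in $I'(s)$ we may replace $\varphi(x)\varphi(\bar x)$ by
$\sum\varphi_i(x)\varphi_i(\bar x)$, at a cost of $C\ell^2/s$.

Fix $i$ and use normal coordinates centered in $\spt\varphi_i$. Let
$P^{jk}=g^{jk}-\nu^j\nu^k$. With Euclidean traces and products,
\[
 2\Theta=\tr P(x)\tr P(\bar x)-2P(x):P(\bar x)+O(a^2),\qquad
 d=|x-\bar x|(1+O(a^2)).
\]
Dropping the terms $O(a^2)$ costs $Ca^2s^{-3/2}m_i=Cm_i/s$. Let
$T=\varphi_iP\mu$. What remains of the $i$-th term of $-I'(s)$ is a
positive multiple of
\begin{equation}\label{eq:fourier}
 \int_{\R^3}|z|^2e^{-s|z|^2}\big(|\tr\hat T(z)|^2-2|\hat T(z)|^2\big)\,dz .
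\end{equation}
Put $b=\hat T(z)(z,z)/|z|^2$. Then $\tr\hat T-b$ is the trace of $\hat T$
on the plane $z^\perp$, so $|\tr\hat T-b|^2\le2|\hat T|^2$. Hence
\[
 |\tr\hat T|^2-2|\hat T|^2\le2\operatorname{Re}\big(\bar b\,\tr\hat T\big),
\]
and \eqref{eq:fourier} is at most $C|\langle\dv\dv T,\,p_s*\tr
T\rangle|$. The bound on the mean curvature says that
$|\dv(P\mu)|\le C\mu$ in coordinates. Moreover
\[
 \dv\dv T=D^2\varphi_i:P\mu+\nabla\varphi_i\cdot\dv(P\mu)
 +\dv\big(\varphi_i\dv(P\mu)\big).
\]
So \eqref{eq:fourier} is at most $C(a^{-2}s^{-1/2}+s^{-1})m_i\le
Cm_i/s$. Sum over $i$.
\end{proof}

\subsection{Exceptional discs}
From now on
\[
 \ell=\delta^{3/5},\qquad\eta=\delta^{1/100}.
\]
Cover $B$ by discs $D_i$ of radius $\ell$ such that the enlarged discs
$20D_i$ have bounded overlap. Put $\beta_i=\ell^2+\ell^{-2}\mD(20D_i)$.
Since the total mass of $\mD$ is $\lesssim\delta^2$,
\begin{equation}\label{eq:beta}
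 \beta_i\lesssim\delta^{4/5},\qquad\sum_i\beta_i\le C,\qquad
 \sum_i\beta_i^2\lesssim\delta^{6/5}.
\end{equation}

Write $v=|\xi|=|\nabla^Vt|$ and $\bar v=v(\bar x)$. Then
\[
 C^{-1}|v-\bar v|^2-d^2\le\Theta\le C(v^2+\bar v^2+d^2).
\]
The part of $\spt\mu$ over $3D_i$ lies in a ball of radius $4\ell$. Take
$\varphi=1$ on the concentric ball of radius $6\ell$. Then $I(\ell^4)\le
C\beta_i$, and Lemma \ref{lem:inter} with $s=\rho^2$ gives
\begin{equation}\label{eq:besov}
 \iint_{\{\pi(x)\in3D_i,\ d\le\rho\}}|v-\bar v|^2\,d\mu\,d\mu
 \le C\beta_i\,\rho^3|\log\rho|
\end{equation}
for $\rho\le\ell^2$. For $\ell^2\le\rho\le\ell$ the left side is at most
$C\rho^2\mD(20D_i)$, so \eqref{eq:besov} holds as well.

\begin{lemma}\label{lem:discs}
Part (1) of Proposition \ref{prop:defect} holds for every
$\gamma<1/200$. Moreover, there are finitely many open discs, with union
$O$, such that the radii of those meeting $D_i$ add up to at most
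$\eta^{-3}\beta_i$, and
\begin{equation}\label{eq:Sbound}
 |\mS|(B)\le\eta^{-3}\delta^2,\qquad|\mS|(B\setminus O)\le\eta\,\delta^2.
\end{equation}
\end{lemma}

\begin{proof}
\textsc{Step 1.} Let $\rho_j=2^{-j}$ for $j\ge j_0$, where $\rho_{j_0}$
is comparable to $\delta^{9/10}$. Call $x\in\spt\mu$ \emph{$j$-bad} if
\[
 \iint_{B^3_{\rho_j}(x)\times B^3_{\rho_j}(x)}|v-\bar v|^2\,d\mu\,d\mu
 >\eta^2j^{-4}\rho_j^4 .
\]
Let $X_j$ be a maximal $2\rho_j$-separated set of $j$-bad points. The
corresponding balls are disjoint. So \eqref{eq:besov} and the bound on
$\mD$ give
\begin{equation}\label{eq:count}
 \#\{x\in X_j:\pi(x)\in2D_i\}\le\frac{C\beta_i\,j^5}{\eta^2\rho_j},\qquad
 \#X_j\lesssim\frac{\delta^2j^4}{\eta^2\rho_j^2}.
\end{equation}
The $\mu$-average of $v$ over $B^3_{\rho_{j_0}}(x)$ is
$\lesssim\delta^{1/10}$. If $x$ is not $j$-bad, the averages at the radii
$\rho_j$ and $\rho_{j+1}$ differ by at most $C\eta j^{-2}$. So if $x$ is
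not $j'$-bad for any $j_0\le j'<j$, the average at radius $\rho_j$ is at
most $C\eta$.

For $y\in B$ let $j(y)\in[j_0,\infty]$ be the least $j$ for which there
is a $j$-bad point over $B_{4\rho_j}(y)$. Put $G=\{j(y)=\infty\}$. By
differentiation, $v\le C\eta$ holds $\mu$-almost everywhere over $G$.

\smallskip\noindent\textsc{Step 2.}
Fix $0\le\zeta\in C_c^\infty(B_1)$ with integral $1$, positive on
$\overline{B_{1/2}}$, and let
\[
 \vartheta(y,\rho)=\rho^{-2}\int\zeta\big((\pi(x)-y)/\rho\big)\,d\mu(x).
\]
We claim that
\begin{equation}\label{eq:theta}
 |\vartheta(y,\rho)-Q|<\tfrac14\qquad\text{for }\rho_{j(y)}<\rho\le\delta^{1/2}.
\end{equation}
First let $\rho\ge\rho_{j_0}$. By \eqref{eq:inner} we have $|\int\dv
Y\,d\mu|\lesssim\delta^2\|Y\|_{C^1}$. Normalize the kernels of
$\vartheta(y,\rho)$ and $\vartheta(0,1/4)$ with respect to $\mA$. Their
difference is the divergence of a compactly supported $Y$ with
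$\|Y\|_{C^1}\lesssim\rho^{-2.1}$. Also $\vartheta(0,1/4)\to Q$ as
$r\to0$. This proves \eqref{eq:theta} in this range.

We now decrease $\rho$ continuously. Suppose \eqref{eq:theta} holds at
the radius $8\rho$. Then the mass over $B_{4\rho}(y)$ is at most
$C\rho^2$. By \eqref{eq:ahl}, the support over $B_{2\rho}(y)$ is covered
by a bounded number of balls of radius $\rho$ centered on it. By Step 1
the integral of $v$ over this set is at most $C\eta\rho^2$.

These facts force $\dist(\vartheta(y,\rho),\mathbb Z)<1/4$ for small
$r$. Otherwise take a sequence of counterexamples and dilate by
$1/\rho$. Group the balls into clusters whose mutual distances diverge,
and translate each cluster to the origin. By Allard's compactness
theorem each cluster converges over $B_2$ to a stationary integral
varifold with horizontal tangent planes. Such a varifold is a sum of
horizontal discs with integer multiplicities. So $\vartheta$ tends to an
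integer, a contradiction. Continuity in $\rho$ now proves
\eqref{eq:theta}.

\smallskip\noindent\textsc{Step 3.}
The Jacobian of $\pi$ on $V$ is $c/J$. Let $\rho\to0$ in
\eqref{eq:theta}. The area formula gives $\sum_{\pi^{-1}(y)}N=Q$ for
almost every $y\in G$. Hence $Q\mA=\pi_\#(cJ^{-1}\mu)$ on $G$, and there
\[
 \mS=\pi_\#\big((2J^{-1}(1-c)-|\xi|^2)\mu\big),\qquad|\mS|\le C\eta^2\mD .
\]
A point $y$ with $j(y)=j<\infty$ lies in $B_{7\rho_j}(\pi(x))$ for some
$x\in X_j$. Keep only those discs $B_{7\rho_j}(\pi(x))$, $x\in X_j$,
that contain such a point. They cover $B\setminus G$. By
\eqref{eq:theta} each of them has $|\mS|$-measure at most $C\rho_j^2$.

Let $O$ be the union of the discs with $\rho_j\ge\delta^3$. The first
bound in \eqref{eq:count} gives the assertion on their radii. The second
shows that $\sum\rho_j^2\lesssim\eta^{-2}\delta^2|\log\delta|^5$ for
these discs. For the other discs, the first bound and \eqref{eq:beta}
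give $\sum\rho_j^2\le\delta^{2.9}$. This proves \eqref{eq:Sbound} and
$\mA(B\setminus G)\le\delta$. Finally
$|\pi_\#\mu-Q\mA|\le|\mS|+\mD+\mH$.
\end{proof}

\subsection{Test fields from growing discs}\label{subsec:grow}
We use the ball construction in the form of \cite[Theorem 4.2]{SS} and
its proof. Given finitely many discs with total radius $R$, there are
families $\mathcal B(s)$, $s\ge0$, of disjoint closed discs with total
radius at most $e^sR$. Their unions contain the given discs and increase
with $s$. Apart from finitely many merging times, each disc keeps its
center and its radius grows like $e^s$.

Let $\mathcal B_i(s)$ arise in this way from the discs of Lemma
\ref{lem:discs} that meet $D_i$. We stop at $s_1=\log(1/\eta)$. The
total radius is then at most $\eta^{-4}\beta_i\le\delta^{3/4}$. Let $O'$
be the union of all the discs obtained. By \eqref{eq:beta} and
\eqref{eq:Sbound}, $\mu(\pi^{-1}O')\le\delta^{1.1}$. H\"older's
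inequality, the bound in $L^{22}$, and \eqref{eq:slice} in Fermi
coordinates give
\begin{equation}\label{eq:small}
 \mH(O')\lesssim\delta^3,\qquad\mP(O')\lesssim\delta^{2.05}.
\end{equation}

Let $\alpha\in(0,1/2)$ be an absolute constant to be chosen. Let $\zeta_i$
be a partition of unity subordinate to the $D_i$, with
$|\nabla\zeta_i|\le C/\ell$. Put $\varrho(s)=\alpha e^{-\alpha
s}/(1-\eta^\alpha)$, a probability density on $[0,s_1]$. For a Lipschitz
matrix field $A$ with compact support in $B$ define
\begin{gather*}
 U_i(y)=\int_0^{s_1}\varrho(s)\sum_{D\in\mathcal B_i(s)}\chi_D(y)\,ds,
 \qquad U=\sum_i\zeta_iU_i,\\
 Y(y)=\sum_i\int_0^{s_1}\varrho(s)\sum_{D\in\mathcal B_i(s)}
 \chi_D(y)\,(\zeta_iA)(y_D)\,(y-y_D)\,ds,
\end{gather*}
where $y_D$ is the center of $D$. These functions are Lipschitz and
vanish outside $O'$. Moreover $0\le U\le1$, and $U=1$ on $O\cap B$.

We compute $\nabla Y$. Differentiating the factor $y-y_D$ gives $UA$, up
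to an error $C\delta^{3/4}\ell^{-1}\|A\|_{\Lip}$. Differentiating
$\chi_D$ contributes only if $y$ lies on a growing circle $\partial D$,
$D\in\mathcal B_i(s)$. For each $i$ this happens for at most one time
$s$. The contribution is at most $\varrho(s)|(\zeta_iA)(y_D)|$, and
$\varrho(s)\le\alpha(U_i(y)+2\eta^\alpha)$. The growing circles of
$\mathcal B_i$ avoid $O\cap D_i$. Therefore
\begin{equation}\label{eq:DY}
 |\nabla Y-UA|\le C_1\alpha\,(U+\eta^\alpha)\,|A|\,\chi_{B\setminus O}
 +C\delta^{0.15}\|A\|_{\Lip}
\end{equation}
almost everywhere, with an absolute constant $C_1$.

We insert mollifications of $Y$ in \eqref{eq:inner}. Since $O$ is open
and $U$, $A$ are continuous, \eqref{eq:DY} holds for them at every point
in the limit. Using \eqref{eq:Sbound} and \eqref{eq:small} we obtain
\begin{equation}\label{eq:stress}
 \Big|\int U\tr A\,d(\mD+\mS)-2\int U\,\xi\cdot A\xi\,d\mu\Big|
 \le C_2\alpha\int U|A|\,d\mD+\delta^{2+\alpha/200}\|A\|_{\Lip}.
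\end{equation}
Here $C_2$, and $C_3$ below, are absolute constants.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:defect}}]
It remains to prove part (2). Let $\mathcal R$ denote any term bounded by
$CK^2\delta^{2+\alpha/200}\|\psi\|_{\Lip}$. Take $A=\psi\,\mathrm{Id}$ in
\eqref{eq:stress}. The terms quadratic in $\xi$ cancel up to $\mathcal
R$. Also $\int(1-U)\,d|\mS|\le\eta\delta^2$. Hence
\[
 \Big|\int\psi\,d\mS\Big|\le C_3\alpha\int U|\psi|\,d\mD+\mathcal R .
\]
Next take the trace-free field $A=|\psi|(\mathrm{Id}-2e\otimes e)$. This
gives
\[
 \int U|\psi|\,d\mD\le2\int U|\psi|(\xi\cdot e)^2d\mu
 +C_3\alpha\int U|\psi|\,d\mD+\mathcal R .
\]
Fix $\alpha$ with $16C_3\alpha\le1$. We have $(\xi\cdot
e)^2\le2(\xi\cdot e+bt)^2+2K^2t^2$, and $\int U\,d\mH\lesssim\delta^3$ by
\eqref{eq:small}. So
\[
 \int U|\psi|\,d\mD\le8\int|\psi|(\xi\cdot e+bt)^2d\mu+\mathcal R .
\]
This proves \eqref{eq:defect} with $\gamma=\alpha/300$.
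\end{proof}

%==============================================
\section{Applications}\label{sec:appl}
%==============================================
\subsection{Stationary solutions of the Cahn--Hilliard equation}
Equilibria of the Cahn--Hilliard equation have a constant chemical
potential,
\begin{equation}\label{eq:CH}
 -\eps\Delta u_\eps+\frac1\eps W'(u_\eps)=\lambda_\eps\in\R .
\end{equation}
The next theorem supplements \cite[Theorem 7.1]{RT} for $n=3$ by the
regularity of the whole limit interface.

\begin{theorem}\label{the:CH}
Let $u_\eps$ be smooth solutions of \eqref{eq:CH} with bounded energy in
an open set $\Omega\subset\R^3$. Suppose that $\lambda_\eps\to\lambda$,
$u_\eps\to u$ in $L^1_{\mathrm{loc}}$, and $\mu_\eps\to2\sigma\mu$. Then
there is a relatively closed set $S$ with $\Ha^2(S)=0$ such that
$\spt\mu\setminus S$ is a real analytic embedded surface with locally
constant multiplicity.

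If $\lambda\neq0$, this surface is the disjoint union of two relatively
open parts. The first has multiplicity one and mean curvature
$\lambda/\sigma$, and it separates the phases. The second is minimal,
has even multiplicity, and lies in the interior of the phase
$\{u=-\operatorname{sign}\lambda\}$. In particular
\[
 \Ha^2\Big(\Omega\cap\overline{\partial^*\{u=1\}}\setminus\partial^*\{u=1\}\Big)=0 .
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{the:intro} with $f=\lambda$ on balls compactly
contained in $\Omega$. Surfaces of class $C^2$ with constant mean
curvature are analytic. The set in the last display is contained in $S$.
\end{proof}

\subsection{Critical points of the Ohta--Kawasaki functional}
These critical points satisfy \eqref{eq:pf} with
$f_\eps=\lambda_\eps-v_\eps$, where $-\Delta v_\eps$ equals $u_\eps$
minus its mean value. Let $n=3$, and let $v$, $\lambda$ and $\mu$ be
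limits as in \cite[Theorem 7.2]{RT}. The potentials $f_\eps$ are locally
bounded in $W^{2,p}$ for all finite $p$, so $f=\lambda-v$ is locally
Lipschitz. Theorem \ref{the:intro} shows that in $\{v\neq\lambda\}$,
outside a closed null set, the hidden boundary is a smooth minimal
surface at which the phase boundary does not accumulate.

\subsection{The Allen--Cahn equation on three-manifolds}
Let $u_\eps$ be solutions of \eqref{eq:CH} with $\lambda_\eps=0$ and
bounded energy on a closed Riemannian $3$-manifold. Every limit of
$(2\sigma)^{-1}\mu_\eps$ is the weight of a stationary integral varifold
\cite{HT,Gua}. By Theorem \ref{the:stat} it is, outside a closed set of
area zero, a smooth embedded minimal surface with locally constant
multiplicity. No bound on the Morse index is needed.

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold},
Ann. of Math. (2) \textbf{95} (1972), 417--491.

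\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{The structure of
stationary one dimensional varifolds with positive density}, Invent.
Math. \textbf{34} (1976), 83--97.

\bibitem{Alm} F.~J. Almgren, \emph{Almgren's big regularity paper},
World Scientific, 2000.

\bibitem{BW} C.~Bellettini and N.~Wickramasekera, \emph{The
inhomogeneous Allen--Cahn equation and the existence of
prescribed-mean-curvature hypersurfaces}, arXiv:2010.05847.

\bibitem{Bra} K.~A. Brakke, \emph{The motion of a surface by its mean
curvature}, Princeton University Press, 1978.

\bibitem{BDF} C.~Brena, C.~De~Lellis and F.~Franceschini,
\emph{$C^\infty$ rectifiability of stationary integral varifolds},
preprint, 2025.

\bibitem{CM} O.~Chodosh and C.~Mantoulidis, \emph{Minimal surfaces and
the Allen--Cahn equation on 3-manifolds: index, multiplicity, and
curvature estimates}, Ann. of Math. (2) \textbf{191} (2020), 213--328.

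\bibitem{GB} K.~Gro{\ss}e-Brauckmann, \emph{New surfaces of constant
mean curvature}, Math. Z. \textbf{214} (1993), 527--565.

\bibitem{Gua} M.~A.~M. Guaraco, \emph{Min-max for phase transitions and
the existence of embedded minimal hypersurfaces}, J. Differential Geom.
\textbf{108} (2018), 91--133.

\bibitem{HS} J.~Hirsch and L.~Spolaor, \emph{Interior regularity for
two-dimensional stationary $Q$-valued maps}, Arch. Ration. Mech. Anal.
\textbf{248} (2024).

\bibitem{HT} J.~E. Hutchinson and Y.~Tonegawa, \emph{Convergence of
phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc.
Var. Partial Differential Equations \textbf{10} (2000), 49--84.

\bibitem{Jer} R.~L. Jerrard, \emph{Lower bounds for generalized
Ginzburg--Landau functionals}, SIAM J. Math. Anal. \textbf{30} (1999),
721--746.

\bibitem{LLW} Y.~Liu, T.~Luo, K.~Wang, J.~Wei, Y.~Wei and K.~Wu,
\emph{Sheeting property and rigidity for stable solutions to the
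Allen--Cahn equation}, arXiv:2610.08499.

\bibitem{Men} U.~Menne, \emph{Second order rectifiability of integral
varifolds of locally bounded first variation}, J. Geom. Anal.
\textbf{23} (2013), 709--763.

\bibitem{OAI} OpenAI, \emph{Almost-everywhere regularity of stationary
integral varifolds}, preprint, September 2026,
\texttt{github.com/openai/math}.

\bibitem{RT} M.~R\"oger and Y.~Tonegawa, \emph{Convergence of
phase-field approximations to the Gibbs--Thomson law}, Calc. Var.
Partial Differential Equations \textbf{32} (2008), 111--136.

\bibitem{San} E.~Sandier, \emph{Lower bounds for the energy of unit
vector fields and applications}, J. Funct. Anal. \textbf{152} (1998),
379--403.

\bibitem{SS} E.~Sandier and S.~Serfaty, \emph{Vortices in the magnetic
Ginzburg--Landau model}, Birkh\"auser, 2007.

\bibitem{Sch} R.~Sch\"atzle, \emph{Lower semicontinuity of the Willmore
functional for currents}, J. Differential Geom. \textbf{81} (2009),
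437--456.

\bibitem{Ser} D.~Serre, \emph{Divergence-free positive symmetric tensors
and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire
\textbf{35} (2018), 1209--1234.

\bibitem{Sim} L.~Simon, \emph{Lectures on geometric measure theory},
Australian National University, 1983.

\bibitem{ST} N.~Soave and S.~Terracini, \emph{The nodal set of solutions
to some elliptic problems: sublinear equations, and unstable two-phase
membrane problem}, Adv. Math. \textbf{334} (2018), 243--299.

\bibitem{SW} N.~Soave and T.~Weth, \emph{The unique continuation
property of sublinear equations}, SIAM J. Math. Anal. \textbf{50}
(2018), 3919--3938.

\bibitem{Tar} L.~Tartar, \emph{Estimations fines des coefficients
homog\'en\'eis\'es}, in: Ennio De Giorgi colloquium, Pitman, 1985,
168--187.

\bibitem{Ton} Y.~Tonegawa, \emph{A diffused interface whose chemical
potential lies in a Sobolev space}, Ann. Sc. Norm. Super. Pisa Cl. Sci.
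(5) \textbf{4} (2005), 487--510.

\bibitem{TW} Y.~Tonegawa and N.~Wickramasekera, \emph{Stable phase
interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew.
Math. \textbf{668} (2012), 191--210.

\bibitem{Wei} G.~S. Weiss, \emph{A homogeneity improvement approach to
the obstacle problem}, Invent. Math. \textbf{138} (1999), 23--50.

\end{thebibliography}
\end{document}
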